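\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\com}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\M}{\overline{M}}
\newcommand{\ww}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\CC}{\operatorname{CC}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\pH}{{}^{\mathfrak p}\mathcal{H}}

\begin{document}

\title[The Yau-Zaslow and KKV formulas, curve by curve]
{The Yau-Zaslow and Katz-Klemm-Vafa formulas, curve by curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

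\begin{abstract}
The Yau-Zaslow formula and its extension to higher genus count the curves
of a linear system on a $K3$ surface all at once. We refine both formulas
to identities for a single curve. Stable maps define a Lagrangian cycle in
the cotangent bundle of the linear system, and hence a Gromov-Witten
invariant of each divisor. In every genus, and for every divisor including
the multiple ones, these invariants are matched with the Gopakumar-Vafa
invariants of the stable sheaves on the divisor.

We then determine which divisors contribute, the lowest genus in which
they do, and the sign of that contribution. As a consequence, the limits
of integral curves of given genus in a primitive class are classified by a
numerical condition.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{The Yau-Zaslow and KKV formulas}
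Fix a nonsingular projective $K3$ surface $S$ and an effective class
$\beta\neq0$ with $\beta^2=2h-2$. Let $\E$ be the Hodge bundle on the
space of stable maps, and let
$$R_{g,\beta}=\int_{[\M_g(S,\beta)]^{red}}c_g(\E^\vee).$$
The BPS counts $r_{g,\beta}$ are defined by
\begin{equation}\label{global}
\sum_{g\geq0}R_{g,\beta}\,u^{2g-2}=\sum_{k|\beta}\sum_{g\geq0}
\frac{r_{g,\beta/k}}{k}\Big(2\sin\frac{ku}{2}\Big)^{2g-2}.
\end{equation}
Klemm, Maulik, Pandharipande and Scheidegger \cite{KMPS} proved the
prediction of Yau and Zaslow \cite{YZ} for all $\beta$: the count
$r_{0,\beta}$ is the coefficient of $q^h$ in $\prod_n(1-q^n)^{-24}$.
Pandharipande and Thomas \cite{PT} later proved the Katz-Klemm-Vafa
formula: $\sum_g r_{g,\beta}\,(y+2+y^{-1})^g$ is the coefficient of $q^h$
in
$$\prod_{n\geq1}\frac{1}{(1-q^n)^{20}(1+yq^n)^2(1+y^{-1}q^n)^2}.$$

Both results concern the whole linear system $B=|\beta|$. They do not say
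what a given divisor contributes, or whether it contributes at all. The
question is hardest for reducible and nonreduced divisors, which are
always present when $\beta$ is divisible.

\subsection{Local invariants}\label{localinv}
\subsubsection{Maps}
The cotangent space of $B$ at $D$ is $H^1(D,\cO_D)$. A stable map
$f:\Sigma\to S$ with image cycle $D$ pulls back a covector $\xi$ to
$H^1(\Sigma,\cO_\Sigma)$. We obtain a section
$$(f,\xi)\mapsto f^*\xi$$
of $\E^\vee$ on $\M_g(S,\beta)\times_BT^*B$. Cap its localized Euler class
with the pull-back of the reduced class, and push the result to $T^*B$.
We will see that the outcome is a conic Lagrangian cycle $\Lambda_g$.
Hence $\Lambda_g$ is the characteristic cycle of a unique constructible
function
$$N_g:B\to\Q.$$
By the index formula, $\int_BN_g\,d\chi=R_{g,\beta}$. In genus 0, $N_0(D)$
is simply the degree of the reduced class on the maps with image cycle $D$.

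\subsubsection{Sheaves}
Let $\cJ$ be the nonsingular moduli space of stable 1-dimensional sheaves
of class $\beta$ with $\chi=1$. Let $\pi:\cJ\to B$ be the support map, and
let $J_D$ be the fiber over $D$. Following Maulik and Toda \cite{MT},
define integers $n_g(D)$ by the Euler characteristics of stalks,
$$\sum_i\chi\Big(\pH^i\big(R\pi_*\Q[\dim\cJ]\big)_D\Big)\,y^i
=\sum_{g\geq0}n_g(D)\,(y+2+y^{-1})^g.$$
In particular, $n_0(D)$ is the topological Euler characteristic $e(J_D)$.
Using \cite{PT}, Shen and Yin \cite[Theorem 0.5]{SY} proved
\begin{equation}\label{sy}
\int_Bn_g\,d\chi=r_{g,\beta}.
\end{equation}

Both sides of \eqref{global} are therefore integrals over $B$. Our main
result is the equality of the integrands. We write $k|D$ if $k$ divides
the multiplicity of every component of $D$.

\begin{Theorem}\label{main}
For every nonzero effective divisor $D$ on $S$,
$$\sum_{g\geq0}N_g(D)\,u^{2g-2}=\sum_{k|D}\sum_{g\geq0}
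\frac{n_g(D/k)}{k}\Big(2\sin\frac{ku}{2}\Big)^{2g-2}.$$
\end{Theorem}

The coefficient of $u^{-2}$ is the local form of the Yau-Zaslow formula,
\begin{equation}\label{zero}
N_0(D)=\sum_{k|D}\frac{e(J_{D/k})}{k^3}.
\end{equation}

\subsection{Roots}
Write $D=\sum d_iC_i$, where $C_i$ is integral of geometric genus $g_i$.
Let
$$\gamma(D)=\sum_{g_i>0}\big(d_i(g_i-1)+1\big).$$
A component $C$ with $D\cdot C<0$ is a nonsingular rational curve, and we
may replace $D$ by its reflection
$$s_C(D)=D+(D\cdot C)\,C.$$
We call $D$ a {\em root} if a sequence of such steps, passing only through
nonzero effective divisors, ends with either
\begin{enumerate}
\item[(i)] a nonsingular rational curve, or
\item[(ii)] a connected nef divisor.
\end{enumerate}
These are the positive roots, in the sense of Kac \cite{Kac1}, attached to
the intersection matrix of the components.

\begin{Theorem}\label{lead}
Let $\gamma=\gamma(D)$.
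\begin{enumerate}
\item[(i)] If $D$ is a positive multiple of a root, then $N_g(D)=0$ for
$g<\gamma$, and $(-1)^\gamma N_\gamma(D)>0$. Otherwise, $N_g(D)=0$ for
all $g$.
\item[(ii)] The contribution $e(J_D)$ to the Yau-Zaslow number is positive
if $D$ is a root with rational components, and is zero otherwise.
\end{enumerate}
\end{Theorem}

Theorem \ref{lead} determines all degenerations of Severi varieties in
primitive classes.

\begin{Theorem}\label{limits}
Let $\beta$ be primitive with $h\geq2$. Let $(S_t,\beta)$ be a deformation
of $(S,\beta)$ over a disk with $\operatorname{Pic}(S_t)=\Z\beta$ for very
general $t$. A divisor $D\in|\beta|$ is a limit of integral curves of
geometric genus $g$ on the surfaces $S_t$, $t\neq0$, if and only if
$$D\text{ is a root}\qquad\text{and}\qquad\gamma(D)\leq g\leq h.$$
\end{Theorem}

\subsection{Earlier work}
For integral rational curves, \eqref{zero} is the comparison of stable
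maps with compactified Jacobians in \cite{Bea,FGS}, see also \cite{Zh}.
Particular reducible and nonreduced divisors were treated by Bryan-Leung
\cite{BL}, Gathmann \cite{Ga} and Wu \cite{Wu}. In higher genus, the
numbers $n_g(D)$ of an integral curve are, up to sign, multiplicities of
Severi strata \cite{MY,MS1,Sh}. They are compared with Hilbert schemes of
points for reduced curves in \cite{MSV}. The independence of $n_g(D)$ from
the choice $\chi=1$ is proved in \cite{DHKSV}. The recent work \cite{OP} on
multiple covers concerns invariants of the whole class.

Sufficient conditions for a divisor to deform as in Theorem \ref{limits}
underlie the constructions of curves in \cite{BHT,CGL,LL}. Our use of
Lagrangian cycles is modeled on Behrend's treatment of Donaldson-Thomas
invariants \cite{Beh}.

\subsection{Proof of Theorem \ref{main}}
We prove Theorems \ref{main} and \ref{lead} for compact divisors on
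arbitrary holomorphic symplectic surfaces. The generality is needed, since
we deform and cover a neighborhood of $D$. There are four steps.
\begin{enumerate}
\item[(i)] The characteristic cycles on both sides specialize in families.
If $D$ has several components, a neighborhood can be deformed so that the
class of $D$ survives and no component does.
\item[(ii)] On both sides, a vanishing cycle operation computes the
invariants of an infinite cyclic cover. Multiples of singular immersed
curves are thereby reduced to simpler divisors.
\item[(iii)] Both cycles lie in one isotropic set. With (i), this allows us
to consider only immersed curves.
\item[(iv)] For the $k$-th multiple of a curve of arithmetic genus $p$, a
single constant remains. It is fixed by \eqref{global} and \eqref{sy}.
\end{enumerate}
Deformation by regluing is taken from Pardon \cite{Par}, and the induction
on multiplicities follows \cite{IP,Par}. Cyclic covers were used for maps
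in \cite{BL} and for sheaves by Toda \cite{To}. The bound in (iii) for
sheaves is that of Migliorini and Shende \cite{MS2}.

The KKV formula is an input in step (iv). In genus 0 the constants are
found directly, so \eqref{zero} depends on neither \cite{KMPS} nor
\cite{PT}.

\section{Symplectic surfaces}

\subsection{Divisors}\label{divs}
A {\em symplectic surface} is a complex surface $U$, not necessarily
compact, with a nowhere vanishing holomorphic 2-form $\sigma$. A
{\em family} is a holomorphic submersion $\cU\to T$ over a ball, with a
relative form making the fibers $U_t$ symplectic surfaces and $U_0=U$. We
write $\Delta$ for a disk.

Divisors are compact, effective and nonzero. Let $D=\sum d_iC_i$ have
support $\Gamma$, and let $\nu_i:\wh C_i\to U$ be the normalizations of the
components. A curve is {\em immersed} if its normalization is. We work
near $D$ and shrink $\cU$ and $T$ freely. In particular, $U$ may be assumed
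to retract onto $\Gamma$.

The classes of the $C_i$ are transported to $U_t$ and have periods
$$\varpi_t(C_i)=\int_{C_i}\sigma_t.$$
The family {\em preserves} $D$ if $\varpi_t(D)=0$ for all $t$. Define the
{\em length} $\ell(D)=\sum d_i$. Each component of a divisor
$D'\subset U_t$ near $D$ is near a subdivisor of $D$. Hence
$$\ell(D')\leq\ell(D),$$
with equality only if each component of $D'$ is near one of the $C_i$. A
holomorphic curve has period zero, so equality forces $\varpi_t(C_i)=0$
for all $i$.

Let $\cB\to T$ be the relative Douady space of divisors near $D$
\cite{Pou}, with central fiber $B$ and universal divisor
$\rho:\cD\to\cB$. Disks transverse to the $C_i$ define a relatively ample
line bundle, so $\rho$ is projective. If $w$ is a local equation of $D$, a
tangent vector $\dot w$ determines the section
$\operatorname{Res}(\dot w\sigma/w)$ of $\omega_D$. By relative duality,
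$$T_DB=H^0(\omega_D),\qquad T^*_DB=H^1(\cO_D),\qquad
\Omega_{\cB/T}=R^1\rho_*\cO_\cD.$$
The additivity of $\dot w/w$ has two consequences.
\begin{enumerate}
\item[(i)] Multiplication by $k$ is a closed embedding near $D/k$, with
codifferential $k$ times restriction. Its image contains all divisors near
$D$ which are divisible by $k$.
\item[(ii)] For a covering $p:\ww U\to U$, the codifferential of the locally
finite map $p_*$ on divisors is pull-back.
\end{enumerate}

A covector $\xi\in H^1(\cO_D)$ is {\em affine} if $\nu_i^*\xi=0$ for all
$i$. Dual to $\nu_i^*$ is the inclusion
$H^0(K_{\wh C_i})\subset H^0(\omega_D)$.

\begin{Lemma}\label{tangent}
At a general member $D$ of a family of divisors on $U$ over a manifold,
every tangent vector has the form $\sum d_i\eta_i$, where
$\eta_i\in H^0(K_{\wh C_i})$ vanishes at the zeros of $d\nu_i$. In
particular, it is annihilated by all affine covectors.
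\end{Lemma}

\begin{proof}
Near a general member, the components can be separated and normalized
simultaneously. At general points of $\Gamma$, the formula for
$\dot w/w$ gives $\eta_i=\pm\sigma(\dot\nu_i,d\nu_i)$. A section of
$\omega_D$ is determined at general points.
\end{proof}

Integral curves of geometric genus $g$ therefore move in at most $g$
dimensions.

\subsection{Regluing}\label{reglue}
A {\em collar} is a small annulus around a point of some $\wh C_i$, lying
in the nonsingular locus of $\Gamma$, with coordinates on a neighborhood
for which
$$\Gamma=\{y=0\},\qquad r<|x|<r',\qquad\sigma=dx\wedge dy.$$
Such coordinates exist. The annulus has a product neighborhood \cite{Siu},
and if $\sigma=b\,dx\wedge dy$, we replace $y$ by $\int_0^yb\,dy$.

Cut $U$ along a hypersurface $|x|=\text{const}$ of the collar, and glue
back by
$$(x,y)\mapsto(x,y+\psi_t(x)),$$
where $\psi_t(x)$ is holomorphic and $\psi_0=0$. The gluing preserves
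$\sigma$, so we obtain a family near $\Gamma$. The period of $C_i$ is
$\pm\oint\psi_t\,dx$, and the other periods vanish. By using multiples of
$t/x$ on several collars, we obtain for any constants $c_i$ a family with
\begin{equation}\label{flux}
\varpi_t(C_i)=c_i\,t.
\end{equation}

A given family can also be reglued, along a collar around a nonsingular
point of $\Gamma$. Hence every family over $T$ preserving $D$ has a
{\em transverse extension}: a family over $T\times\Delta$, equal to the
given one at $s=0$, with $\varpi_{t,s}(D)=s$. All divisors near $D$ lie
over $s=0$.

\subsection{Sheaves}
A compactly supported 1-dimensional sheaf $F$ with $\chi(F)=1$ is stable,
for any polarization, exactly when all its proper subsheaves have
$\chi\leq0$. It is a module over its Fitting support. The moduli space
$$\pi:\cJ\to\cB$$
is the closed subspace of Simpson's relative moduli space \cite{Sim} for
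$\cD\to\cB$ on which the Fitting support equals $\cD$. Hence $\pi$ is
projective.

\begin{Lemma}\label{smooth}
If the family preserves $D$, then $\cJ\to T$ is smooth of relative
dimension $D^2+2$. If moreover $D$ is integral, then $\cB\to T$ is smooth.
\end{Lemma}

\begin{proof}
By Serre duality, $\Ext^2(F,F)=\com$. The moduli space for a transverse
extension is thus formally cut out by one equation in
$$\Ext^1(F,F)\times T\times\Delta.$$
It is supported on $s=0$, so the equation is a unit times a power of $s$.
The restriction to $s=0$ is smooth over $T$. The dimension is given by
Riemann-Roch. For $\cB$, the same argument applies with the obstruction
space $H^1(\omega_D)=\com$.
\end{proof}

The functions $n_g$ are now defined on every symplectic surface as in
Section \ref{localinv}. They vanish at $D$ if $J_D$ is empty. Let $\Omega$
denote the nondegenerate Serre pairing on $T_F\cJ=\Ext^1(F,F)$.

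\begin{Lemma}\label{ham}
For $F\in J_D$, $\xi\in H^1(\cO_D)$ and $v\in\Ext^1(F,F)$,
$$\langle\xi,d\pi(v)\rangle=\pm\,\Omega(\xi\cdot\id_F,v).$$
If $\xi\cdot\id_F=0$, then $\xi$ is affine.
\end{Lemma}

\begin{proof}
Locally, $F$ is the cokernel of a square matrix $X$, and $v$ is given by a
matrix $\dot X$. For $w=\det X$, we have
$\dot w/w=\operatorname{tr}(X^{-1}\dot X)$. So $d\pi$ is induced by the
local trace
$$\mathcal{E}xt^1(F,F)\to\cO_D(D)=\omega_D.$$
On $H^1$, the same map induces the Serre trace on
$\Ext^2(F,F)=H^1(\mathcal{E}xt^1(F,F))$. The formula follows because the
local trace is $\cO_D$-linear.

If $\xi\cdot\id_F=0$, then it vanishes in the subspace
$H^1(\mathcal{E}nd\,F)$ of $\Ext^1(F,F)$. Taking the trace on the nonzero
vector bundle $\nu_i^*F/\text{torsion}$ gives $\nu_i^*\xi=0$.
\end{proof}

\subsection{Stable maps}
The analytic stack $\M_g(\cU/T)$ of stable maps from connected curves to
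the fibers has as charts the relative Douady spaces of maps from versal
families of nodal curves. We consider the part lying over $\cB$. Since
$\cD\to\cB$ is projective, the image cycle map
$$\dv:\M_g(\cU/T)\to\cB$$
is proper, and the direct image of $f^*T_{\cU/T}$ has a two-term
resolution by vector bundles. The obstruction property of this complex is
a statement about Artin rings and holds as in the algebraic case. The cone
construction of \cite{BF} then yields a virtual class in rational
Borel-Moore homology, of complex dimension $g-1+\dim T$, compatible with
Gysin restriction in $T$.

Suppose the family preserves $D$. The {\em reduced class} is the virtual
class of a transverse extension. It lives on $\M_g(\cU/T)$, has dimension
$g+\dim T$, and is again compatible with restriction in $T$.

The choice of extension does not matter. Reglue a given extension, with
parameter $s_1$, along a fixed collar, with parameter $s_2$. All stable
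maps lie over $s_1+s_2=0$, so the Gysin restrictions to $s_1=0$ and $s_2=0$
agree. For a $K3$ surface, we may use a deformation transverse to the
Noether-Lefschetz locus of $\beta$, which gives the usual reduced class
\cite{KT,MP}.

\begin{Lemma}\label{imm}
There is a family over $\Delta$, preserving every component of $\Gamma$,
in which all rational curves on $U_t$, $t\neq0$, near a rational component
of $\Gamma$ are immersed.
\end{Lemma}

\begin{proof}
The components can be treated independently. Let $\nu:\proj^1\to U$ be the
normalization of one of them, with normal sheaf $N$ and ramification
divisor $R$ of degree $r$. The form $\sigma$ identifies $N/\text{torsion}$
with $K(-R)$, so
$$\chi(N)=-1,\qquad H^1(N)=H^0(\cO(R))^\vee.$$
Reglue along a collar around a nonsingular point $x=0$ by
$$\psi=s\,x^{-1}+t_1x^{-2}+\dots+t_rx^{-r-1}.$$
The Kodaira-Spencer class pairs with $\phi\in H^0(\cO(R))$ as
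$\oint\phi\psi\,dx$. A nonzero $\phi$ has degree at most $r$, so it cannot
vanish to order $r+1$. The Kodaira-Spencer map is therefore onto $H^1(N)$.

Hence the total space of genus 0 maps is nonsingular of dimension $r$ at
$\nu$. It lies over $s=0$. It is finite over the $r$-dimensional space of
the $t_j$, since rational curves do not move. So it is \'etale outside a
proper analytic subset of that space. At an \'etale point, the normal sheaf
has no sections, and the map is an immersion. Restrict to a general line.
\end{proof}

\section{Lagrangian cycles}

\subsection{Conventions}\label{conv}
We use the following standard facts about a complex manifold $A$, see
\cite{Gin,KS,Sab}.
\begin{enumerate}
\item[(C1)] The characteristic cycle $\CC$ identifies constructible
functions on $A$ with conic Lagrangian cycles in $T^*A$. For a submanifold,
$\CC(1_V)=(-1)^{\dim V}[T^*_VA]$. If $q:A\to A'$ is proper on the support of
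$\alpha$, then $\CC(q_*\alpha)=q_*\CC(\alpha)$. The right side is the
refined pull-back to $A\times_{A'}T^*A'$ followed by push-forward.
\item[(C2)] For a holomorphic function $\mu$, let $\Phi_\mu\alpha(x)$ be
$\alpha(x)$ minus the Euler integral of $\alpha$ over the Milnor fiber at
$x$. It vanishes if $d\mu_x$ is not in the support of $\CC(\alpha)$, and it
equals $\alpha(x)$ if $\mu$ is constant on the support of $\alpha$. On
perverse sheaves, $\Phi_\mu$ is induced by vanishing cycles. Nearby and
vanishing cycles are perverse exact and commute with proper direct image.
\item[(C3)] For a perverse sheaf on $A\times\Delta$, the characteristic
cycles of its nearby cycles at the points $t\in\Delta$ are the fibers of one
analytic cycle in $T^*A\times\Delta$, all of whose components dominate
$\Delta$.
\item[(C4)] For a proper map $\pi$ from a manifold to $A$, every covector
$\xi$ in the characteristic cycle of $\pH^i(R\pi_*\Q)$ satisfies
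$\xi\circ d\pi=0$ at some point of the fiber.
\end{enumerate}

\subsection{The Gromov-Witten function}\label{gwf}
Let $j:B\to A$ be a holomorphic map to a manifold for which $j\circ\dv$ is
proper. Give $\M_g(U)$ its reduced structure, which does not change
homology. The universal map then factors through $\cD$. Hence
$$(f,\xi)\mapsto f^*j^*\xi$$
is a holomorphic section of $\E^\vee$ on $\M_g(U)\times_AT^*A$. Apply its
localized Euler class to the pull-back of the reduced class, and push
forward to the image $Z\subset T^*A$ of the zero locus. We obtain a class
$\Lambda_g(j)$ of dimension $\dim A$.

If $f^*j^*\xi=0$, then $j^*\xi$ is affine, since each normalized component
of $\dv(f)$ is dominated by a normalized component of the domain. By Lemma
\ref{tangent}, the canonical 1-form of $T^*A$ vanishes on $Z$. So $Z$ is
conic and isotropic, and $\Lambda_g(j)$ is a Lagrangian cycle.

Localized Euler classes commute with refined pull-back and proper
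push-forward. Therefore
\begin{equation}\label{funct}
\Lambda_g(q\circ j)=q_*\Lambda_g(j)
\end{equation}
whenever both sides are defined. For a closed embedding $j$, we define
$N_g$ by
$$\CC(j_*N_g)=\Lambda_g(j).$$
Locally, every holomorphic map from $B$ to a manifold factors through a
given embedding. By \eqref{funct} and (C1), $N_g$ is independent of the
embedding, and the same equation holds for all $j$.

The construction also applies if the stable maps are given locally constant
weights. For a covering $p:\ww U\to U$, the map $\M_g(\ww U)\to\M_g(U)$ is
\'etale and respects reduced classes, and its fibers are the sets of lifts.
By \eqref{funct} and Section \ref{divs}(ii), we obtain the following rule.
\begin{enumerate}
\item[(L)] If $p$ is finite, then $\sum_{p_*\ww D=D}N_g(\ww D)$ is the value
at $D$ of the function obtained by weighting each stable map by its number
of lifts. The same holds for an infinite cyclic cover, with divisors and
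lifts counted modulo deck transformations.
\end{enumerate}

\subsection{Support and specialization}
Let $\delta(D)$ be the coefficient of a fixed power of $u$ in the
difference of the two sides of Theorem \ref{main}. Near any divisor,
$\delta$ is a finite linear combination of the functions $N_g$ and $k_*n_g$,
where $k_*$ is push-forward under multiplication by $k$.

\begin{Proposition}\label{supp}
For any local embedding $B\subset A$, the cycle $\CC(\delta)$ is supported
on covectors whose restrictions to $B$ are affine.
\end{Proposition}

\begin{proof}
For $N_g$, this was shown above. For $n_g$, it follows from (C4) and Lemma
\ref{ham}. For $k_*n_g$, use Section \ref{divs}(i).
\end{proof}

Consider a family over $\Delta$ preserving $D$, and embed
$\cB\subset A\times\Delta$. A collection of constructible functions
$\alpha_t$ on the fibers is {\em flat} if the cycles $\CC(\alpha_t)$ are the
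fibers of an analytic cycle in $T^*A\times\Delta$ whose components dominate
$\Delta$. Flat collections form a vector space. It contains the indicator
function of any closed submanifold of $\cB$ which is smooth over $\Delta$.
A flat collection which vanishes for all $t\neq0$ also vanishes for $t=0$.

\begin{Proposition}\label{flat}
The functions $N_g$, $k_*n_g$ and $\delta$ are flat.
\end{Proposition}

\begin{proof}
Apply the construction of Section \ref{gwf} to the reduced class of the
family. The resulting class has dimension $\dim A+1$, and its support has
fibers of dimension at most $\dim A$. So it is a cycle whose components
dominate $\Delta$. By compatibility with Gysin restriction, its fibers are
the cycles $\Lambda_g$.

The family preserves $D/k$ whenever $k|D$. By Lemma \ref{smooth} and (C2),
the nearby cycles of $\pH^i(R\pi_*\Q[\dim\cJ])$ at $t$ are the corresponding
perverse sheaves for $U_t$. Now apply (C3).
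\end{proof}

\subsection{Cyclic covers}\label{cyc}
Fix a collar. Intersection with its hypersurface $|x|=\text{const}$ defines
a class $a\in H^1(U,\Z)$ and an infinite cyclic cover
$$p:\ww U\to U$$
with deck generator $\tau$. The class $a$ vanishes on every $\wh C_i$, so
the components of $p^{-1}(\Gamma)$ are compact and birational to their
images. A {\em lift} of $D$ is a connected divisor $\ww D$ with
$p_*\ww D=D$. There are finitely many modulo $\tau$, and all have length
$\ell(D)$.

The {\em dual graph} of $\Gamma$ has the components and singular points as
vertices, and the branches at singular points as edges. If it contains a
cycle, we place the collar around a branch in the cycle. Then
$a|_\Gamma\neq0$, and $p$ has no section over $\Gamma$. The support of a
lift therefore either has more components than $\Gamma$, or is a partial
normalization of $\Gamma$ of smaller arithmetic genus.

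Over the collar, a divisor $D'$ near $D$ has sheets $y_1(x),\dots,y_d(x)$.
Their sum is, up to sign, a coefficient of the Weierstrass polynomial, so
$$\mu(D')=\oint\big(y_1(x)+\dots+y_d(x)\big)\,dx$$
is a holomorphic function on $B$. The image of $a$ in $H^1(\cO_{D'})$ is
represented by the \v Cech cocycle 1 on the collar. Up to a constant, its
pairing with a tangent vector is $\oint\!\oint(\dot w/w)\,dy\,dx$. After
rescaling $\mu$, we conclude
\begin{equation}\label{dmu}
d\mu=a\in H^1(\cO_{D'}).
\end{equation}

\begin{Proposition}\label{cover}
We have $\Phi_\mu\delta(D)=\sum\delta(\ww D)$, where the sum is over the
lifts of $D$ modulo $\tau$.
\end{Proposition}

\begin{proof}
It suffices to prove the formula for $N_g$ and $n_g$, since
$\mu(kD')=k\mu(D')$.

\vspace{6pt}\noindent{\bf Maps.}
Write $N_g=N'+N''$ according to whether $f^*a\in H^1(\Sigma,\Z)$ vanishes or
not. The condition is open and closed. By the exponential sequence,
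$H^1(\Sigma,\Z)$ injects into $H^1(\cO_\Sigma)$. By \eqref{dmu}, $d\mu$
avoids the support of $\CC(N'')$, so $\Phi_\mu N''(D)=0$.

The maps defining $N'$ are those which lift. Since $p^*a=0$, the function
$\mu\circ p_*$ is locally constant, so $\mu$ is constant on the support of
$N'$. By (C2) and (L),
$$\Phi_\mu N'(D)=N'(D)=\sum N_g(\ww D).$$

\vspace{6pt}\noindent{\bf Sheaves.}
Let $z\in\com^*$ act on $\cJ$ by tensoring with the flat line bundle of
holonomy $z^a$. The generating vector field is $a\cdot\id$. By Lemma
\ref{ham} and \eqref{dmu}, the critical scheme of $\mu\circ\pi$ is the fixed
locus $\cJ^{\com^*}$, which is nonsingular. So $\mu\circ\pi$ is a Morse-Bott
function. Its Hessian is invariant, and hence pairs the positive and
negative weight parts of the normal bundle perfectly. The structure group
of the Hessian thus reduces to the special orthogonal group, and the rank 1
local system of vanishing cycles is trivial. Near $J_D$, the vanishing
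cycles of $\Q[\dim\cJ]$ are therefore
\begin{equation}\label{mb}
\Q_{\cJ^{\com^*}}[\dim\cJ^{\com^*}].
\end{equation}

Let $F\in J_D$ be fixed. The cocycle $a\cdot\id_F$ is a coboundary, so
$p^*F$ has an endomorphism $\theta$ with $\tau^*\theta=\theta+1$. Over each
compact subcurve, $\theta$ satisfies a polynomial equation. Hence $p^*F$ is
a locally finite sum of generalized eigensheaves, which $\tau$ permutes
freely, and each has compact support. As $F$ is simple, they form one orbit.
So $F=p_*\ww F$ for a stable sheaf $\ww F$, unique modulo $\tau$.

Conversely, let $\ww F$ be stable with $\chi=1$. The Harder-Narasimhan
filtration of $p_*\ww F$ is $\com^*$-invariant, so comes from $\ww F$. Hence
$p_*\ww F$ is semistable, and stable since $\chi=1$. The weight
decomposition of the tangent space is
$$\Ext^1(F,F)=\bigoplus_{n\in\Z}\Ext^1(\ww F,\tau^n\ww F).$$
Near $J_D$, the fixed locus is thus the disjoint union of the moduli spaces
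attached to the lifts $\ww D$. Push \eqref{mb} forward by $\pi$ and take
perverse cohomology. The maps $p_*$ on divisors are finite, hence perverse
exact, and the formula for $n_g$ follows from (C2).
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Reducible support}\label{redu}
We prove $\delta(D)=0$ on all symplectic surfaces by induction on
$k=\ell(D)$.

Suppose $D$ has at least two components. Choose nonzero constants $c_i$ with
$\sum d_ic_i=0$. The family \eqref{flux} preserves $D$. For $t\neq0$, every
divisor on $U_t$ near $D$ has length less than $k$ by Section \ref{divs}.
So $\delta$ vanishes for $t\neq0$, and $\delta(D)=0$ by Proposition
\ref{flat}.

It remains to treat $D=kC$, where $C$ is integral of arithmetic genus $p$.
Let $B_1$ be the manifold of divisors near $C$. Near $kC$, we now know that
$\delta$ is supported on $kB_1$. We view $\delta$ as a function on $B_1$. Its
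characteristic cycle in $T^*B_1$ consists of affine covectors by Proposition
\ref{supp}.

\subsection{Nonsingular curves}
If $C$ is nonsingular, the only affine covector is 0. So $\delta$ is locally
constant on $B_1$. By Proposition \ref{flat}, $\delta(kC)$ is constant in
families of pairs $(U,C)$.

The deformation of $U$ to the normal bundle of $C$, with the form
$\sigma/t$, is such a family \cite{DEL}. Its central fiber is $T^*C$. Since
the moduli space of curves is connected,
$$\delta(kC)=c_{p,k}$$
depends only on $p$ and $k$.

\subsection{Singular curves}
We use a second induction, on $p$. For integral curves of arithmetic genus
$p$, let
$$\epsilon(C)=\delta(kC)-c_{p,k}.$$

\begin{Proposition}\label{const}
The function $\epsilon$ vanishes.
\end{Proposition}

\begin{proof}
Let $V$ be an irreducible component of the closure of the support of
$\epsilon$, and let $C\in V$ be general. Then $\epsilon(C)\neq0$, so $C$ is
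singular, and $\epsilon=\epsilon(C)\cdot1_V$ near $C$. The conormal vectors
of $V$ are affine. Dually,
$$H^0(K_{\wh C})\subset T_CV.$$
By Lemma \ref{tangent}, equality holds, and every holomorphic 1-form on
$\wh C$ vanishes at the zeros of $d\nu$. In positive genus, $K_{\wh C}$ has
no base points. So either $C$ is immersed, or $C$ is rational and $V$ is a
point.

Suppose $C$ is immersed. Its dual graph has a cycle, and we choose a collar
as in Section \ref{cyc}. The class $a$ vanishes on the normalizations of the
curves of $V$ near $C$, so $\mu$ is constant on $V$. On the other hand, $a$
is nonzero in $H^1(C,\Z)\subset H^1(\cO_C)$, so $\mu$ is a submersion on
$B_1$ and $\Phi_\mu$ kills constants. By Proposition \ref{cover},
$$\epsilon(C)=\Phi_\mu\epsilon(C)=\Phi_\mu\delta(kC)=\sum\delta(\ww D).$$
Each lift has length $k$, and its support is reducible or of arithmetic
genus less than $p$. The sum vanishes, a contradiction.

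On every symplectic surface, $\epsilon$ is therefore supported on rational
curves which are not immersed. In the family of Lemma \ref{imm}, $\epsilon$
vanishes for $t\neq0$. It is flat by Lemma \ref{smooth} and Proposition
\ref{flat}, so it vanishes for $t=0$.
\end{proof}

\subsection{The constant}
Choose a projective $K3$ surface with a class $L$ as follows:
\begin{enumerate}
\item[(i)] for $p=0$, $L$ is a nonsingular rational curve,
\item[(ii)] for $p=1$, $L$ is the fiber of an elliptic fibration with
integral fibers,
\item[(iii)] for $p\geq2$, $L$ is an ample generator of the Picard group
with $L^2=2p-2$.
\end{enumerate}
In each case, $|L|=\proj^p$ consists of integral curves of arithmetic genus
$p$, and all divisors in $|kL|$ have length at most $k$. By Section
\ref{redu} and Proposition \ref{const}, $\delta$ equals $c_{p,k}$ on $k|L|$
and vanishes elsewhere. Equations \eqref{global} and \eqref{sy} give
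$$0=\int_{|kL|}\delta\,d\chi=(p+1)\,c_{p,k}.$$
Both inductions are complete, and Theorem \ref{main} is proven. \qed

\vspace{6pt}
For the coefficient of $u^{-2}$, no global input is needed. Let $C$ be
nonsingular. If $p=0$, then $N_0(kC)=k^{-3}$ by the Aspinwall-Morrison
formula, $J_C$ is a point, and $J_{nC}$ is empty for $n>1$ by Lemma
\ref{smooth}. If $p>0$, then $N_0(kC)=0$. A nonzero class in $H^1(C,\Z)$
defines a $\com^*$-action on $J_{nC}$, which has no fixed points by Lemma
\ref{ham}, so $e(J_{nC})=0$.

\section{The leading term}

\subsection{Conservation}\label{conss}
By the Riemann-Hurwitz formula, a stable map with image cycle $D$ has genus
at least $\gamma=\gamma(D)$. Hence $N_g(D)=0$ for $g<\gamma$. If the genus
is exactly $\gamma$, the domain is a tree of nonsingular curves. It consists
of rational curves and of one connected \'etale cover of degree $d_i$ of each
$\wh C_i$ of positive genus.

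Call $D$ {\em simple} if $d_i=1$ whenever $g_i>0$. For simple $D$, let
$$m(D)=(-1)^\gamma n_\gamma(D).$$
If $\gamma>0$, then $D$ is not divisible, and Theorem \ref{main} gives
$m(D)=(-1)^\gamma N_\gamma(D)$. If $\gamma=0$, then $m(D)=e(J_D)$ is obtained
from $N_0$ by inverting \eqref{zero}.

Let $D$ be simple, and consider a family over $\Delta$ preserving $D$. Choose
a holomorphic map $\kappa:\cB\to\com^\gamma$, vanishing at $D$, whose
differentials at $D$ pull back to a basis of $\bigoplus_iH^1(\cO_{\wh C_i})$.

\begin{Lemma}\label{cons}
Let $D$ be simple.
\begin{enumerate}
\item[(i)] For all small $(t,v)\in\Delta\times\com^\gamma$, we have
$m(D)=\sum m(D')$. The sum is over the simple $D'\subset U_t$ near $D$ with
$\gamma(D')=\gamma$ and $\kappa(D')=v$.
\item[(ii)] For the cover attached to a collar, $m(D)=\sum m(\ww D)$. The sum
is over the lifts modulo $\tau$.
\item[(iii)] If $D$ is connected and reduced with at most two components,
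then $m(D)>0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $f$ be a stable map of genus $\gamma$ with image cycle $D'$ near $D$. The
domain is a tree of nonsingular curves. Each component of positive genus
specializes to a subtree containing some $\wh C_i$ of positive genus, so it
maps birationally to a component of multiplicity 1. Hence $D'$ is simple
with $\gamma(D')=\gamma$.

The classes $f^*d\kappa_1,\dots,f^*d\kappa_\gamma$ form a frame of $\E^\vee$.
So the $d\kappa_i$ and the affine covectors span $H^1(\cO_{D'})$. By Lemma
\ref{tangent}, the map $(t,\kappa)$ is finite on the image of $\dv$ near $D$.
The reduced class of the family pushes forward to a multiple $e$ of the
fundamental class of a neighborhood of 0 in $\Delta\times\com^\gamma$. On
each fiber, $\Lambda_\gamma(\kappa)$ is then $e$ times the zero section, and
$$\kappa_*N_\gamma=(-1)^\gamma e$$
is independent of $(t,v)$. This proves (i) for $N_\gamma$, and hence for $m$.

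Every stable map of genus $\gamma$ lifts to the cyclic cover. So (ii) follows
in the same way from (L).

In case (iii), there are finitely many stable maps of genus $\gamma$ over
$D$, and at least one. The moduli space therefore has the expected dimension
$\gamma$. The reduced class is a nonzero effective cycle, and $e>0$.
\end{proof}

\begin{Proposition}\label{pos}
For every simple divisor, $m(D)\geq0$.
\end{Proposition}

\begin{proof}
We use induction on the length. If $D$ has several components, apply Lemma
\ref{cons}(i) to the family of Section \ref{redu}. If $D$ is integral, apply
Lemma \ref{cons}(iii). Otherwise $D=kC$ with $C$ rational and $k>1$, and we
use induction on $p_a(C)$. By Lemmas \ref{imm} and \ref{cons}(i), and the
cases already treated, we may assume $C$ is immersed. If $C$ is singular,
apply Lemma \ref{cons}(ii). If not, $J_{kC}$ is empty.
\end{proof}

\subsection{Gluing}

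\begin{Proposition}\label{glue}
Let $E$ be a divisor and $C$ an integral curve for which $E+C$ is simple. If
$m(E)>0$ and $E\cdot C>0$, then $m(E+C)>0$.
\end{Proposition}

\begin{proof}
By Lemma \ref{cons} and Proposition \ref{pos}, we may replace the pair
$(E,C)$ in two ways.
\begin{enumerate}
\item[(a)] In a family preserving both $E$ and $C$, each nearby fiber
contains a nearby pair $(E',C')$ with the same values of $\gamma$ and with
$m(E')>0$. Then $m(E+C)\geq m(E'+C')$.
\item[(b)] On a cyclic cover, $E$ has a lift with $m(\ww E)>0$. Since
$\ww E\cdot p^*C>0$, some lift $\ww C$ satisfies $\ww E\cdot\ww C>0$. Then
$m(E+C)\geq m(\ww E+\ww C)$.
\end{enumerate}
Let $\Gamma$ be the support of $E+C$. We use induction on $\ell(E)$. Neither
replacement raises $\ell(E)$. If $\ell(E)$ is unchanged, neither lowers the
number of components of $\Gamma$. If that number is also unchanged, (a)
preserves $p_a(\Gamma)$, while (b) lowers it when the collar is placed in a
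cycle of the dual graph.

\vspace{6pt}\noindent{\bf Case of three or more components.}
There is a nonzero choice of periods \eqref{flux} preserving both $E$ and
$C$. Some component of $E$ has nonzero period, so (a) lowers $\ell(E)$.

\vspace{6pt}\noindent{\bf Case of two components.}
We use induction on $p_a(\Gamma)$. By Lemma \ref{cons}(iii), we may assume a
component $R$ has multiplicity at least 2 in $E+C$. Then $R$ is rational. Let
$R'$ be the other component. By (a) and Lemma \ref{imm}, we may assume the
rational components are immersed. By (b), we may assume the dual graph has no
cycle. The rational components are then nonsingular, and $R\cap R'$ is one
point.

Suppose $R\cdot R'=1$, and write $E=bR+b'R'$. Since $J_E$ is nonempty,
$E^2\geq-2$. If $R'$ is rational, this forces $b'\leq1$. If not, $b'\leq1$ by
simplicity. If $C=R$, then $b\geq1$ and $E\cdot C=b'-2b<0$. If $C=R'$, then
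$b\geq2$, and either $b'=0$ or $R'$ is rational, so $E^2<-2$. Both are
impossible.

Hence $R\cdot R'\geq2$. Choose coordinates at the intersection point with
$R=\{y=0\}$ and $\sigma=dx\wedge dy$, and reglue by $\psi_t=t$ along a collar
of $R$ around this point. A neighborhood of $R'$ is unchanged, while $R$
becomes $\{y=\pm t\}$ there. A given curve near $R'$ is transverse to it for
all but finitely many $t$. The curves of geometric genus $\gamma(R')$ near
$R'$ depend on at most $\gamma(R')$ parameters. So for general $(t,v)$ in
Lemma \ref{cons}(i), replacement (a) leads to an earlier case or to two
curves meeting in at least two points. Now (b) lowers $p_a(\Gamma)$ or leads
to an earlier case.

\vspace{6pt}\noindent{\bf Case of one component.}
Here $C$ is rational with $C^2>0$, so $C$ is singular. Make $C$ immersed by
(a), apply (b), and use induction on $p_a(C)$.
\end{proof}

\subsection{Reflections}

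\begin{Lemma}\label{refl}
Let $C$ be a nonsingular rational curve, and let $D$ be a divisor with a
component other than $C$.
\begin{enumerate}
\item[(i)] If $J_D\neq\emptyset$, then $s_C(D)$ is effective and
$J_{s_C(D)}\neq\emptyset$.
\item[(ii)] If $D$ is simple and $m(D)>0$, then $m(s_C(D))>0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Work near $\Gamma\cup C$, and choose a family \eqref{flux} which preserves
$D$ and has $\varpi_t(C)=t$. The Kodaira-Spencer class is nonzero in
$H^1(N_{C/U})$, so $C\subset\cU$ has normal bundle $\cO(-1)^{\oplus2}$. The
flop $\cU^+$ of $C$ is the elementary modification of \cite{BR}. It is smooth
over $\Delta$ with central fiber $U$, and the identification of the two
families over $t\neq0$ acts on $H_2(U,\Z)$ by $s_C$. The relative symplectic
form extends by Hartogs' theorem.

Consider an analytic arc of divisors, on fibers with $t\neq0$, tending to $D$
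in $\cU$. Its limit in $\cU^+$ is an effective divisor supported on
$\Gamma\cup C$ of class $s_C(D)$, hence equal to $s_C(D)$. For (i), Lemma
\ref{smooth} provides such an arc carrying stable sheaves, and the support
map for $\cU^+$ is proper. For (ii), the proof of Lemma \ref{cons}(i)
provides such an arc on which $m>0$ at points arbitrarily near $D$. Apply
Lemma \ref{cons}(i) and Proposition \ref{pos} to $\cU^+$.
\end{proof}

\subsection{Proof of Theorem \ref{lead}}\label{pflead}
Suppose $J_D\neq\emptyset$. Then $D$ is connected. If $D$ is a multiple of a
nonsingular rational curve, it is reduced by Lemma \ref{smooth}. Otherwise,
either $D$ is nef or Lemma \ref{refl}(i) lowers its length. Hence
\begin{equation}\label{nec}
J_D\neq\emptyset\quad\Longrightarrow\quad D\text{ is a root}.
\end{equation}
With Theorem \ref{main} and Section \ref{conss}, we obtain all the vanishing
statements of Theorem \ref{lead}.

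Next, we reduce to simple divisors. The group $\pi_1(U)=\pi_1(\Gamma)$ is the
free product of the $\pi_1(\wh C_i)$ and a free group. Let $H$ be a choice,
for each $i$ with $g_i>0$, of a connected \'etale cover of $\wh C_i$ of degree
$d_i$. The projections of the free product onto its factors extend these
covers to $U$. Let
$$p:U_H\to U$$
be their fiber product. Every divisor $\ww D$ on $U_H$ with $p_*\ww D=D$ is
simple with $\gamma(\ww D)=\gamma$. A stable map of genus $\gamma$ over $D$ has
$|\operatorname{Aut}H|$ lifts to $U_H$ if its components of positive genus
are the covers $H$, and has none otherwise. For $\gamma>0$, (L) gives
\begin{equation}\label{etale}
(-1)^\gamma N_\gamma(D)=\sum_H\frac{1}{|\operatorname{Aut}H|}
\sum_{p_*\ww D=D}m(\ww D).
\end{equation}
For $\gamma=0$, we have $U_H=U$ and use \eqref{zero} instead. A multiple of a
root with $\gamma>0$ is again a root. By Proposition \ref{pos}, Theorem
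\ref{lead} is now a consequence of the following result.

\begin{Proposition}
Let $D$ be a root. For every $H$, there is a divisor $\ww D$ on $U_H$ with
$p_*\ww D=D$ and $m(\ww D)>0$.
\end{Proposition}

\begin{proof}
Consider divisors supported on $\Gamma$ whose multiplicity along each $C_i$
of positive genus is 0 or $d_i$. Call such a divisor {\em good} if it equals
$p_*\ww E$ with $m(\ww E)>0$. The {\em blocks} are the rational $C_i$ and the
divisors $d_iC_i$ with $g_i>0$. We have three rules.
\begin{enumerate}
\item[(i)] Blocks are good, by Lemma \ref{cons}(iii).
\item[(ii)] Let $E$ be good and $K$ a block with $E\cdot K>0$, not contained
in $E$ if it has positive genus. Then $E+K$ is good. Indeed, some component
over $K$ meets $\ww E$ positively, and Proposition \ref{glue} applies.
\item[(iii)] If $E$ is good and $C\neq E$ is a nonsingular rational component
of $\Gamma$, then $s_C(E)$ is good. Indeed, $p^{-1}(C)$ is a disjoint union of
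nonsingular rational curves. Apply Lemma \ref{refl}(ii) to each in turn.
\end{enumerate}
By (i) and (iii), roots which reduce to a nonsingular rational curve are
good, and we may assume $D$ is connected and nef.

We follow the argument of \cite[Lemma 5.3]{Kac2}. Let $E\leq D$ be a maximal
good divisor, and suppose $G=D-E\neq0$. By (ii), $E\cdot C\leq0$ for every
component $C$ of $G$. So $E\cdot G\leq0$, and $G$ is nef since $D$ is. Hence
$G$ is orthogonal to all components of $E$, and $E$ to all components of $G$.
By connectedness, $E$ and $G$ both have the same support as $D$. All
components of $D$ are therefore rational and orthogonal to $D$, and $U_H=U$.

If $D$ has several components, they are $(-2)$-curves forming an affine
Dynkin diagram. For any component $C$, the divisor $D-C$ has square $-2$. It
is a positive real root \cite[Chapters 5 and 6]{Kac2}, so it reduces to a
single component and is good. Since $(D-C)\cdot C=2$, $D$ is good by (ii).

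Otherwise, $D=kC$ with $C$ rational of arithmetic genus 1. By Lemmas
\ref{imm} and \ref{cons} and Proposition \ref{pos}, we may assume $C$ is
nodal. Its cyclic cover is a chain of rational curves. The sum of $k$
consecutive ones has $m>0$ by Proposition \ref{glue}, so $m(D)>0$ by Lemma
\ref{cons}(ii).
\end{proof}

\subsection{Proof of Theorem \ref{limits}}
Suppose $D$ is a limit of integral curves of geometric genus $g$. Certainly
$g\leq h$. Integral curves carry stable sheaves with $\chi=1$, so $J_D$ is
nonempty, and $D$ is a root by \eqref{nec}. The normalizations have a stable
limit with image cycle $D$, so $g\geq\gamma(D)$.

Conversely, let $D$ be a root with $\gamma=\gamma(D)\leq g\leq h$. By Theorem
\ref{lead}, $N_\gamma(D)\neq0$. The family $S_t$ preserves $D$. By Proposition
\ref{flat}, the surfaces $S_t$ carry stable maps of genus $\gamma$ whose image
cycles $D_t$ tend to $D$. For very general $t$, all members of
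$|\beta|=\proj^h$ on $S_t$ are integral, so $D_t$ is an integral curve of
geometric genus at most $g$.

In the versal deformation of a planar curve singularity, the locus of total
delta invariant at least $n$ has pure codimension $n$ \cite{DH}. The curves of
geometric genus at most $g$ therefore form a locus of dimension at least $g$
at $D_t$. By Lemma \ref{tangent}, those of smaller genus move in fewer than
$g$ dimensions. Hence $D_t$, and therefore $D$, is a limit of integral curves
of geometric genus exactly $g$. \qed

\end{document}
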